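\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\widetilde{\mathcal{O}}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\Kh}{K_h^{(1)}}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\dist}{dist}

\title{Contraction Decompositions for Every Graph Class\\ Excluding an Induced Minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Contraction decompositions underlie many approximation schemes and subexponential algorithms for cut and connectivity problems. They are known for $H$-minor-free graphs and for unit disk graphs but, to our knowledge, not even for disk graphs of arbitrary radii. We determine exactly which hereditary classes have them, in the fractional form that these algorithms use.

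We prove that every $H$-induced-minor-free graph has, for every $p\ge2$, a short list of edge sets such that each edge lies in at most a $1/p$ fraction of the sets, and contracting any one set leaves treewidth $\Oh_H(p^8\log p)$. This covers disk graphs and all string graphs, and no geometric representation is needed. Conversely, a hereditary class that excludes no induced minor has no such lists, for any bound on the treewidth. For string graphs we also prove the bound $\Oh(p\log^3 n)$.

As a consequence, \textsc{Edge Bipartization} and \textsc{Edge Multiway Cut} can be solved in randomized time $2^{\Ot(\sqrt k)}\cdot n^{\Oh(1)}$ on string graphs, and in randomized time $2^{\Ot(k^{8/9})}\cdot n^{\Oh(1)}$ on $H$-induced-minor-free graphs.
\end{abstract}

\section{Introduction}

Many algorithms for planar graphs give up a small fraction of the input in order to reach bounded treewidth. In Baker's technique \cite{Baker} this fraction is deleted. For problems about cuts and connectivity, deletion is the wrong operation, and Klein \cite{Klein} showed that one can contract instead: the edges of a planar graph can be partitioned into $p$ sets such that contracting any one of them leaves treewidth $\Oh(p)$. This \emph{contraction decomposition theorem} was extended to graphs of bounded genus \cite{DHM} and, using the Graph Minors Structure Theorem, to $H$-minor-free graphs \cite{DHK}.

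Marx, Misra, Neuen, and Tale \cite{MMNT} built a framework for subexponential parameterized algorithms on such decompositions. A solution of size $k$ meets one of the $p$ sets in at most $k/p$ elements, and these can be guessed. The rest of the set is untouched by the solution. If the problem is a constraint satisfaction problem (CSP) whose constraints are permutations, then each connected piece of this rest behaves like a single variable, and the contracted instance can be solved by dynamic programming. Related results were obtained independently in \cite{BLLSX1}, and the vertex version of the framework was extended to $H$-minor-free graphs in \cite{RCD}.

It is natural to ask how far the underlying decomposition reaches. Excluding a minor is not necessary. Panolan, Saurabh, and Zehavi \cite{PSZ} proved a relaxed contraction decomposition theorem for unit disk graphs, and Bandyapadhyay et al.\ \cite{BLLSX2} proved the full statement for this class. These proofs cut the plane into cells of the size of a disk, and we know of no such theorem for disks of arbitrary radii, let alone for intersection graphs of curves (\emph{string graphs}).

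All of these classes exclude some graph as an \emph{induced minor}. The main tool for $H$-induced-minor-free graphs is that they have balanced separators of size $\Oh_H(\sqrt m)$, where $m$ is the number of edges \cite{Lee,KL,DRSW}. Very recently, this tool gave $2^{\Ot(k^{2/3})}\cdot n^{\Oh(1)}$ time algorithms for deleting $k$ vertices to reach bounded treewidth \cite{LPSXZ}. (The $\Ot$-notation hides factors polylogarithmic in $k$.) That approach does not apply to cut problems, where the graph that remains after the deletion may be dense and have large treewidth.

Our main contribution is a contraction decomposition theorem for all these classes. Call a nonempty list $F_1,\dots,F_T$ of edge sets \emph{$p$-thin} if every edge belongs to at most $T/p$ of them. A partition into $p$ sets is the simplest example. Thinness is the only property of the partition that the algorithms above need for edge problems: however the edges are weighted, some $F_i$ carries at most a $1/p$ fraction of the weight.

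\begin{theorem}\label{thm:main}
For every graph $H$ there is a constant $c_H$ such that the following holds. Given an $H$-induced-minor-free graph $G$ with $n$ vertices and $m$ edges and an integer $p\ge2$, one can compute in time $(n+m)^{\Oh(p)}$ a $p$-thin list $F_1,\dots,F_T$ with $T=\Oh(p\log(m+2))$ and, for every $i$, a tree decomposition showing that
\[\tw(G/F_i)\le c_H\cdot p^8\log p.\]
\end{theorem}

The hypothesis cannot be weakened, so we obtain a complete classification. A class is \emph{hereditary} if it is closed under deleting vertices.

\begin{theorem}\label{thm:char}
For a hereditary class $\CC$ of simple graphs, the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item Some graph $H$ is not an induced minor of any graph in $\CC$.
\item There is a function $f$ such that, for every $p$, every $G\in\CC$ has a $p$-thin list $F_1,\dots,F_T$ with $\tw(G/F_i)\le f(p)$ for all $i$.
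\end{enumerate}
\end{theorem}

On minor-free graphs and unit disk graphs, Theorem~\ref{thm:main} is weaker than the known theorems in three ways: it gives a thin list and not a partition, its bound is polynomial and not linear in $p$, and its running time is polynomial only for fixed $p$. We do not know if these differences can be removed. On the other hand, our proof is short and does not use the Graph Minors Structure Theorem. For string graphs, a separate argument achieves linear dependence on $p$ at the price of logarithmic factors.

\begin{theorem}\label{thm:string}
Given a string graph $G$ (without a representation) and $p\ge2$, one can compute in time $(n+m+p)^{\Oh(1)}$ a $p$-thin list $F_1,\dots,F_T$ with $T=\Oh(p\log(m+2))$, together with tree decompositions of the graphs $G/F_i$ of width $\Oh(p\log^3n)$.
\end{theorem}

With these theorems, the method of \cite{MMNT} applies to every edge-deletion problem that is a permutation CSP (Theorem~\ref{thm:csp}). For two standard cut problems we obtain the following.

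\begin{corollary}\label{cor:fpt}
\textsc{Edge Bipartization} and \textsc{Edge Multiway Cut}, parameterized by the solution size $k$, can be solved in randomized time $2^{\Ot(\sqrt k)}\cdot n^{\Oh(1)}$ on string graphs, and in randomized time $2^{\Ot(k^{8/9})}\cdot n^{\Oh(1)}$ on $H$-induced-minor-free graphs for every fixed $H$.
\end{corollary}

To our knowledge, no algorithm with running time $2^{o(k)}\cdot n^{\Oh(1)}$ was known for either problem even on disk graphs. As the bound of Theorem~\ref{thm:main} does not depend on $n$, it also gives approximation schemes by the method of \cite{Klein}. Here is one example, which includes string graphs of bounded average degree.

\begin{corollary}\label{cor:tsp}
For fixed $H$ and $c$, the problem of finding a shortest closed walk through all vertices has a polynomial-time approximation scheme on connected unweighted $H$-induced-minor-free graphs with at most $cn$ edges.
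\end{corollary}

\subsection{Technical overview}

By a standard reweighting argument, it suffices to solve a weighted problem. Given edge weights, we have to find one set $F$ with a $1/p$ fraction of the weight such that $G/F$ has small treewidth. The earlier proofs take $F$ from a layering of an embedding. We have no embedding, and applying separators recursively loses a factor of $\log n$, because every level of the recursion pays for the same edges again. The proof is organized around paying for each edge only once.

\paragraph{Highly Connected Pairs.}
Suppose that two vertices cannot be separated by $q$ edges. Putting the value $1/q$ on every edge connects them fractionally, and the same fractional solution works for all such pairs at once. The \textsc{Steiner Forest} algorithm of Goemans and Williamson \cite{GW} therefore connects all these pairs using a $2/q$ fraction of the weight. So our task reduces to contracting a few edges such that the vertices we wish to merge become highly connected.

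\paragraph{A Hierarchy of Small Cuts.}
We split $G$ recursively along cuts with $\Oh(p)$ edges. At each step we choose the partition that locally minimizes the sum of the squared cut sizes of its parts. This one rule ensures that the boundary of each part is well linked inside the part, and that a small cut can split off only a bounded number of parts. Hence two sufficiently large connected groups of parts become highly connected once their boundaries are tied together. Hierarchies of well-linked sets go back to R\"acke \cite{Racke} and Chekuri, Khanna, and Shepherd \cite{CKS}. Ours is close in spirit to the unbreakable decompositions of Cygan et al.\ \cite{CLPPS} and Korhonen \cite{Korhonen}.

\paragraph{Clusters and Links.}
We group the parts into clusters of bounded size. To each cluster we assign a set of edges, its \emph{link}, that ties its boundary together. A link may reach arbitrarily deep into the hierarchy, but on each lower level it uses only a bounded number of \emph{special} clusters per part. Special clusters are simply placed in all bags of their level. The links of all other clusters are pairwise disjoint, and this is what removes the factor of $\log n$.

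\paragraph{Marking Clusters.}
On each level, the clusters form an induced minor of $G$ of bounded degree. In such a graph we can mark vertices of small total weight whose \emph{deletion} leaves small treewidth. This is the only step that uses the excluded induced minor. Qualitatively it is due to Dvo\v{r}\'ak \cite{Dvorak16}, and we give a direct proof with a polynomial bound. Contracting the links of the marked clusters, and then the Steiner forest, merges the boundaries of all marked clusters of a level into one vertex. For treewidth, this is almost as good as deleting them.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation and states the tools for the structural part. Section~\ref{sec:csp} defines the problems and derives Corollary~\ref{cor:fpt} from two statements proved later. Theorems~\ref{thm:main} and~\ref{thm:string} are proved in Section~\ref{sec:structure}. Section~\ref{sec:alg} contains the algorithms and Section~\ref{sec:kernel} the preprocessing they need. Appendix~\ref{sec:lower} completes the proof of Theorem~\ref{thm:char}.

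\section{Preliminaries}\label{sec:prelim}

\subsection{Basics}

Graphs may have parallel edges. Loops are discarded, and membership in a graph class refers to the underlying simple graph. For $A\subseteq V(G)$, let $\delta(A)$ be the set of edges with exactly one end in $A$, and let $d(A)=|\delta(A)|$. The \emph{ports} of $A$ are the vertices of $A$ incident with an edge of $\delta(A)$. We say that $A$ \emph{splits} a set $Z$ if both $Z\cap A$ and $Z\setminus A$ are nonempty. The number of edges between disjoint sets $A$ and $B$ is $e(A,B)$. The open and closed neighborhoods of $A$ are $N(A)$ and $N[A]$. For a function $w$ and a set $X$, we write $w(X)=\sum_{x\in X}w(x)$. Weights are nonnegative rationals, and $\log$ is binary.

For $F\subseteq E(G)$, an \emph{$F$-component} is a component of $(V(G),F)$, and $G/F$ arises by contracting every $F$-component to a vertex. We use the standard notions of tree decomposition and treewidth \cite{book}.

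\begin{observation}\label{obs:tw}
If every bag of a tree decomposition of $G$ meets at most $t+1$ of the $F$-components, then $\tw(G/F)\le t$. For $Z\subseteq F$, we have $\tw(G/(F\setminus Z))\le\tw(G/F)+|Z|$.
\end{observation}

\begin{proof}
For the first claim, replace each vertex by its $F$-component. For the second, replace each $F$-component by the $(F\setminus Z)$-components that it contains. This adds at most $|Z|$ elements to a bag.
\end{proof}

\subsection{Induced Minors and String Graphs}

An \emph{induced minor} of $G$ is obtained by deleting vertices and contracting edges. Equivalently, its vertices correspond to disjoint connected \emph{branch sets} in $G$, and two vertices are adjacent exactly when their branch sets are. Let $\Kh$ be the clique $K_h$ with every edge subdivided once. Every simple graph on at most $h$ vertices is an induced minor of $\Kh$. We therefore fix $h\ge3$ and assume $H=\Kh$. Hidden constants may depend on $h$.

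The next theorem was stated by Korhonen and Lokshtanov \cite{KL}, extending work of Lee \cite{Lee}. A flaw in the original arguments was repaired in \cite{DRSW}.

\begin{theorem}[Davies, Rz\k{a}\.zewski, Spalding-Jamieson, Walczak \cite{DRSW}]\label{thm:sep}
In a simple $\Kh$-induced-minor-free graph with $n\ge2$ vertices and $m$ edges, one can find in polynomial time a set of $\Oh(\sqrt m)$ vertices whose deletion leaves components with at most $2n/3$ vertices.\footnote{The output can be checked. If this routine is implemented with randomization, then our algorithms that call it become Las Vegas algorithms. All other steps in Section~\ref{sec:structure} are deterministic.}
\end{theorem}

We use the usual combinatorial description of string graphs (see \cite{Lee}). A graph $G$ is a string graph if there are a planar graph $P$ and nonempty connected sets $R_v\subseteq V(P)$, for $v\in V(G)$, such that distinct $u,v$ are adjacent exactly when $R_u\cap R_v\ne\emptyset$. String graphs are closed under induced minors and exclude $K_5^{(1)}$.

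\subsection{Steiner Forests}

\begin{theorem}[Goemans and Williamson \cite{GW}]\label{thm:gw}
There is a polynomial-time algorithm that, given a connected graph $G$ with edge costs $c\ge0$ and vertex sets $Z_1,\dots,Z_r$, finds $F\subseteq E(G)$ such that each $Z_i$ lies in one $F$-component and the following holds. If $x\colon E(G)\to\mathbb{R}_{\ge0}$ satisfies $x(\delta(A))\ge1$ for every $A$ that splits some $Z_i$, then $c(F)\le2\sum_e c(e)x(e)$.
\end{theorem}

\section{Permutation CSPs and Cut Problems}\label{sec:csp}

\subsection{Problem Definitions}

We use the edge-deletion problem of \cite{MMNT} in the following form. An assignment $\alpha\colon V(G)\to D$ \emph{violates} an edge $e$, with ends ordered as $(u,v)$, unless $\pi_e(\alpha(u))=\alpha(v)$.

\medskip\noindent
\fbox{\begin{minipage}{0.96\textwidth}
\textsc{Perm CSP Edge Deletion}\hfill\textbf{Parameter:} $k$\\
\textbf{Input:} A graph $G$, a domain $D$, a list $D_v\subseteq D$ for each vertex $v$, a partial injection $\pi_e$ from $D$ to $D$ for each edge $e$, a set $W\subseteq E(G)$ of deletable edges, and an integer $k\ge2$.\\
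\textbf{Question:} Is there an assignment with $\alpha(v)\in D_v$ for all $v$ that violates at most $k$ edges, all of them in $W$?
\end{minipage}}

\begin{theorem}\label{thm:csp}
Let $N=|W|+|D|+2$. Up to a factor polynomial in the input size, \textsc{Perm CSP Edge Deletion} can be solved in time $N^{\Oh(k^{8/9}\log k)}$ on $H$-induced-minor-free graphs, and in time $N^{\Oh(\sqrt k\log^3N)}$ on string graphs.
\end{theorem}

\subsection{Reductions}

\textsc{Edge Bipartization} asks for at most $k$ edges whose deletion makes $G$ bipartite. This is the case $D=\{0,1\}$ with $\pi_e(a)=1-a$. \textsc{Edge Multiway Cut} asks for at most $k$ edges whose deletion separates a given set of terminals from one another. Here $D$ is the set of terminals, every $\pi_e$ is the identity, and each terminal $t$ has the list $\{t\}$. All other lists equal $D$.

\subsection{Kernels and Subexponential FPT Algorithms}

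\begin{lemma}\label{lem:kernel}
There is a randomized polynomial-time algorithm that, given an instance of either problem on a graph $G$, solves it or outputs an instance of \textsc{Perm CSP Edge Deletion} on a contraction of $G$, with the same $k$ and with $|W|+|D|\le2^{\mathrm{polylog}(k)}$. A no-instance always gives a no-instance, and a yes-instance gives a yes-instance with probability at least $2/3$.
\end{lemma}

Both graph classes are closed under contraction, so Corollary~\ref{cor:fpt} follows from Lemma~\ref{lem:kernel} and Theorem~\ref{thm:csp}.

\section{Structural Analysis}\label{sec:structure}

Sections~\ref{sec:degree}--\ref{sec:contract} prove the following weighted version of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:weighted}
Given a $\Kh$-induced-minor-free graph $G$, edge weights $w$, and $p\ge2$, one can find a set $F\subseteq E(G)$ with $w(F)\le w(E(G))/p$ and a tree decomposition of $G/F$ of width $\Oh(p^8\log p)$. The running time is $(n+m)^{\Oh(p)}$ times a polynomial in the encoding length of $w$.
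\end{theorem}

\subsection{Graphs of Bounded Degree}\label{sec:degree}

Graphs in this subsection are simple. We first derive a weighted separator theorem from Theorem~\ref{thm:sep}, simulating weights by copies of vertices. A \emph{twin} of $v$ is a vertex with the same closed neighborhood as $v$.

\begin{lemma}\label{lem:twins}
Adding a twin of a vertex, or a vertex of degree one, to a $\Kh$-induced-minor-free graph keeps it $\Kh$-induced-minor-free.
\end{lemma}

\begin{proof}
Suppose that the new graph contains $\Kh$ as an induced minor, with branch sets $B_i$ for the clique vertices and $B_{ij}$ for the subdivision vertices. We may assume that each $B_{ij}$ is a single vertex $s_{ij}$. Indeed, take a shortest path in $B_{ij}$ from a neighbor of $B_i$ to a neighbor of $B_j$. Only its last vertex has a neighbor in $B_j$. We call this vertex $s_{ij}$, move the rest of the path to $B_i$, and discard the rest of $B_{ij}$.

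A vertex of degree one cannot be an $s_{ij}$ or, as $h\ge3$, a whole set $B_i$. So if it is used, it is a leaf of some $B_i$ and can be discarded. Now let $v'$ be a new twin of $v$. If only $v'$ is used, replace it by $v$. If both are used, they cannot be $s_{ij}$ and a vertex of $B_i$, since then $B_i$ would be adjacent to $B_j$. As they are adjacent, they lie in the same $B_i$, and $v'$ can be discarded. In each case the old graph contains $\Kh$ as an induced minor, a contradiction.
\end{proof}

For vertex weights $s$ and a vertex set $C$, let $\|C\|=\big(\sum_{v\in C}s(v)^2\big)^{1/2}$.

\begin{lemma}\label{lem:wsep}
There is a constant $\gamma\ge1$ such that the following holds. Let $Q$ be a nonempty $\Kh$-induced-minor-free graph of maximum degree at most $\Delta$, where $\Delta\ge1$, with positive vertex weights $s$. In polynomial time one can find $X\subseteq V(Q)$ such that $s(X)\le\gamma\sqrt\Delta\,\|V(Q)\|$ and every component $C$ of $Q-X$ has $\|C\|\le0.9\,\|V(Q)\|$.
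\end{lemma}

\begin{proof}
Let $\lambda=100|V(Q)|/\max_vs(v)$, let $a(v)=\lceil\lambda s(v)\rceil$, and let $M=\sum_va(v)^2$. By the triangle inequality,
\[\sqrt M\le\lambda\|V(Q)\|+\sqrt{|V(Q)|}\le1.01\,\lambda\|V(Q)\|.\]
Build a graph $\widehat Q$ by replacing each $v$ with a clique of $a(v)$ twins and attaching $a(v)-1$ leaves to each of these twins. A twin together with its leaves is a \emph{unit} of $v$. The graph $\widehat Q$ has $M=|V(Q)|^{\Oh(1)}$ vertices. Since $a(u)a(v)\le(a(u)^2+a(v)^2)/2$, it has at most $2\Delta M$ edges. By Lemma~\ref{lem:twins}, we can apply Theorem~\ref{thm:sep} to it and get a separator $Y$ of size $\Oh(\sqrt{\Delta M})$.

Let $X$ consist of those $v$ for which more than a tenth of the units meet $Y$. Then $\lambda s(X)\le a(X)\le10|Y|$, which gives the bound on $s(X)$. Let $C$ be a component of $Q-X$. The units of vertices of $C$ that avoid $Y$ form a connected subgraph of $\widehat Q-Y$. Hence $0.9\sum_{v\in C}a(v)^2\le2M/3$, and $\lambda\|C\|\le\sqrt{20M/27}\le0.9\,\lambda\|V(Q)\|$.
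\end{proof}

The next lemma is a quantitative form of Dvo\v{r}\'ak's theorem that graphs of bounded degree with strongly sublinear separators are fractionally fragile \cite{Dvorak16}. Setting aside a few heavy vertices before applying a separator is also the idea of \cite{Dvorak22}.

\begin{lemma}\label{lem:fragile}
Let $Q$ be a $\Kh$-induced-minor-free graph of maximum degree at most $\Delta$ with vertex weights $c$, and let $\Delta,p\ge2$. In polynomial time one can find $X\subseteq V(Q)$ with $c(X)\le c(V(Q))/p$ and a tree decomposition of $Q-X$ of width $\Oh(\Delta p^2\log(\Delta p))$.
\end{lemma}

\begin{proof}
We may assume that $Q$ is connected, and that $c$ is not identically zero, as otherwise $X=V(Q)$ works. Define smoothed weights
\[s(v)=\sum_{u\in V(Q)}c(u)\,(2\Delta)^{-\dist(u,v)}.\]
Then $s$ is positive, $s\ge c$, and $s(u)\le2\Delta\,s(v)$ for adjacent $u,v$. At most $\Delta^j$ vertices have distance $j$ from a given vertex, so $s(V(Q))\le2c(V(Q))$.

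Let $\theta=1/\lceil24\gamma p\sqrt\Delta\rceil$. We process connected sets $C$ recursively, starting with $V(Q)$. Let
\[B_C=\{v\in C: s(v)\ge\theta\|C\|\},\]
and note that $|B_C|\le\theta^{-2}$. If $\|C\setminus B_C\|\le0.9\|C\|$, let $X_C=\emptyset$. Otherwise obtain $X_C$ by applying Lemma~\ref{lem:wsep} to $Q[C\setminus B_C]$. The children of $C$ are the components of $Q[C\setminus(B_C\cup X_C)]$. Every child $C'$ has $\|C'\|\le0.9\|C\|$, so the recursion ends. Let $X$ be the union of the sets $X_C$.

If $X_C\ne\emptyset$, then $\|C\setminus B_C\|>0.9\|C\|$, and therefore
\[s(X_C)\le\gamma\sqrt\Delta\,\|C\setminus B_C\|\le\frac{\gamma\sqrt\Delta}{0.9}\sum_{v\in C\setminus B_C}s(v)\cdot\frac{s(v)}{\|C\|}.\]
Fix a vertex $v$. The sets $C$ with $v\in C\setminus B_C$ form a chain. Along this chain the ratios $s(v)/\|C\|$ stay below $\theta$ and grow by a factor of at least $1/0.9$ in each step, so they sum to at most $10\theta$. Hence
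\[c(X)\le s(X)\le12\gamma\sqrt\Delta\,\theta\cdot s(V(Q))\le c(V(Q))/p.\]

Give the node $C$ of the recursion tree the bag $B_C\cup(N(C)\setminus X)$. Each vertex of $Q-X$ belongs to exactly one $B_C$, and a child $C'$ of $C$ has $N(C')\subseteq N(C)\cup B_C\cup X_C$. So these bags form a tree decomposition of $Q-X$, and each $u\in N(C)\setminus X$ lies in $B_{C^*}$ for some ancestor $C^*$ of $C$. Suppose that $C^*$ is $j$ levels above $C$, and let $v\in C$ be a neighbor of $u$. Then
\[\theta\|C^*\|\le s(u)\le2\Delta\,s(v)\le2\Delta\|C\|\le2\Delta\cdot0.9^j\|C^*\|.\]
Thus $j=\Oh(\log(\Delta/\theta))$, and every bag has $\Oh(\theta^{-2}\log(\Delta/\theta))$ vertices.
\end{proof}

\subsection{A Hierarchy of Small Cuts}\label{sec:hierarchy}

Components can be handled separately in Theorem~\ref{thm:weighted}. So we fix a connected graph $G$ with at least two vertices, and set
\[q=4p,\qquad\tau=6q,\qquad\Delta=2\tau^3.\]
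A set $U\subseteq V(G)$ with $d(U)\le\tau$ is a union of some of the at most $\tau+1$ components of $G-\delta(U)$. All such sets can therefore be listed in time $(n+m)^{\Oh(p)}$.

We define a tree of vertex sets, called \emph{pieces}, whose root is $V(G)$. The \emph{potential} of a family $\CU$ of vertex sets is $\sum_{P\in\CU}d(P)^2$. To define the children of a piece $S$ with $|S|\ge2$, start with the partition of $S$ into singletons. Apply the following moves for as long as one of them strictly decreases the potential of the partition.
\begin{description}
\item[Merge:] Replace some of the parts, but not all of them, by their union $U$, provided that $d(U)\le\tau$.
\item[Split:] Replace one part by two nonempty sets $P_1,P_2$ that partition it, provided that $d(P_1)\le\tau$ and $d(P_2)\le\tau$.
\end{description}
The potential is an integer of size at most $4m^2$, so there are at most $4m^2$ moves. The parts of the final partition $\CP(S)$ are the \emph{children} of $S$. There are at least two of them, so the number of pieces is less than $2n$. Every piece $P$ is a singleton or has $d(P)\le\tau$. Since $G$ is connected, every piece other than the root has $d(P)\ge1$.

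We call a family $\CU\subseteq\CP(S)$ \emph{heavy} if its potential exceeds $\tau^2$. The \emph{ports of a family} are the ports of its members.

\begin{lemma}\label{lem:stable}
Let $S$ be a piece with $|S|\ge2$.
\begin{enumerate}[label=(\alph*)]
\item If $\CU\subsetneq\CP(S)$ is heavy, then its union $U$ has $d(U)>\tau$.
\item Let $P\in\CP(S)$ and $A\subseteq V(G)$. Let $b_1$ and $b_2$ count the edges of $\delta(P)$ whose end in $P$ lies inside and outside $A$, respectively. Then $\min(b_1,b_2)\le3\,e(P\cap A,P\setminus A)$.
\item Every $P\in\CP(S)$ induces a connected subgraph.
\end{enumerate}
\end{lemma}

\begin{proof}
If (a) failed, merging $\CU$ would decrease the potential.

For (b), let $x=e(P\cap A,P\setminus A)$. By symmetry assume $b_1\le b_2$, and suppose that $3x<b_1$. Then $A$ splits $P$, so $P$ is not a singleton and $b_1+b_2=d(P)\le\tau$. The sets $P\cap A$ and $P\setminus A$ have cut sizes $b_1+x$ and $b_2+x$, and both are at most $\tau$. Moreover,
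\[(b_1+x)^2+(b_2+x)^2\le b_1^2+b_2^2+\tfrac43b_1b_2+\tfrac29b_1b_2<(b_1+b_2)^2.\]
So a split decreases the potential, a contradiction.

If $G[P]$ were disconnected, let $A$ be one of its components. As $G$ is connected, $b_1,b_2\ge1$, which contradicts (b).
\end{proof}

The next lemma says that a small cut of $G$ cannot separate two heavy families, even if it passes through the interior of the children.

\begin{lemma}\label{lem:heavy}
Let $S$ be a piece with $|S|\ge2$ and let $d(A)\le q$. There are no two heavy families $\CU_1,\CU_2\subseteq\CP(S)$ such that all ports of $\CU_1$ are inside $A$ and all ports of $\CU_2$ are outside $A$.
\end{lemma}

\begin{proof}
Suppose there are. Let $\CU$ consist of the children with $b_1>b_2$, in the notation of Lemma~\ref{lem:stable}(b), and let $U$ be their union. Then $\CU_1\subseteq\CU$ and $\CU_2\subseteq\CP(S)\setminus\CU$. Lemma~\ref{lem:stable}(a) gives $d(U)>\tau$ and $d(S\setminus U)>\tau$.

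Consider an edge $uv$ with $u\in U$ and $v\in S\setminus U$. If $u\notin A$, the edge is counted by $\min(b_1,b_2)$ at the child containing $u$. If $v\in A$, the same holds at the child containing $v$. Otherwise it is an edge of $\delta(A)$ between different children. By Lemma~\ref{lem:stable}(b), the sum of $\min(b_1,b_2)$ over all children is at most three times the number of edges of $\delta(A)$ inside children. Hence $e(U,S\setminus U)\le3d(A)\le\tau/2$, and
\[d(U)+d(S\setminus U)=2e(U,S\setminus U)+d(S)\le2\tau,\]
a contradiction.
\end{proof}

\subsection{Clusters and Links}\label{sec:links}

Let $S$ be a piece with $|S|\ge2$. Two children of $S$ are \emph{adjacent} if an edge of $G$ joins them. Since $G[S]$ is connected, so is this adjacency graph. A child $P$ with $d(P)>\tau$ is a \emph{hub}. A hub consists of a single vertex, with which we identify it, and it forms a heavy family on its own.

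\begin{lemma}\label{lem:clusters}
The children of $S$ that are not hubs can be partitioned in polynomial time into connected families, called \emph{clusters}, of potential at most $\Delta$, such that each cluster is heavy, or is adjacent to a hub, or equals $\CP(S)$.
\end{lemma}

\begin{proof}
Remove the hubs from the adjacency graph and consider one component. If it is not heavy, make it a cluster. It is adjacent to a hub unless it equals $\CP(S)$. If it is heavy, take a rooted spanning tree of it. While the remaining tree is heavy, choose a deepest node whose subtree is heavy, and cut this subtree off as a cluster. The node has potential at most $\tau^2$ and at most $\tau$ neighbors, so the cluster has potential at most $\tau^2+\tau^3$. Whatever remains at the end is not heavy, and we add it to the last cluster that was cut off, to which it is adjacent. The potential stays at most $2\tau^2+\tau^3\le\Delta$.
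\end{proof}

A cluster $K$ satisfies $\sum_{P\in K}d(P)\le\Delta$. So it has at most $\Delta$ ports and is adjacent to at most $\Delta$ other clusters. A cluster of $S$ is \emph{special} if one of its members contains a port of $S$, and \emph{ordinary} otherwise. There are at most $d(S)\le\tau$ special clusters. Every port of $S$ is a hub or a port of a special cluster.

For a cluster $K$, let $E_K$ consist of all edges between different members of $K$ and, if $K$ is adjacent to a hub, of one edge from $K$ to a hub. We define the \emph{links} of clusters and pieces from the bottom up. A singleton piece has the empty link, and
\[L(K)=E_K\cup\bigcup_{P\in K}L(P),\qquad\qquad L(S)=\bigcup_{K\text{ special cluster of }S}L(K).\]

\begin{lemma}\label{lem:disjoint}
The links of the ordinary clusters, taken over all pieces, are pairwise disjoint.
\end{lemma}

\begin{proof}
Fix an edge $e$, and let $S_0\subset S_1\subset\dots\subset V(G)$ be the pieces that contain both of its ends. Only clusters of these pieces can have $e$ in their link. At most one cluster $K$ of $S_0$ does, since this requires $e\in E_K$. For $i\ge1$, only the cluster of $S_i$ that contains $S_{i-1}$ can, and only if $e$ is in the link of a special cluster of $S_{i-1}$. So the clusters whose links contain $e$ form a chain in which all but the topmost are special.
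\end{proof}

\begin{lemma}\label{lem:tie}
Let $S$ be a piece with $|S|\ge2$ and let $\CK$ be a set of clusters of $S$. Let $Z$ consist of the hubs of $S$ and the ports of the clusters in $\CK$. If $d(A)\le q$ and $\delta(A)\cap L(K)=\emptyset$ for all $K\in\CK$, then $A$ does not split $Z$.
\end{lemma}

\begin{proof}
We use induction on $|S|$. Let $K\in\CK$ and $P\in K$. We claim that $A$ does not split the ports of $P$. This is clear if $P$ is a singleton. Otherwise $\delta(A)$ avoids $L(P)\subseteq L(K)$, and the claim follows from the induction hypothesis applied to $P$ and its special clusters.

The family $K$ is connected by edges of $E_K$. The ends of these edges are ports, and none of the edges is in $\delta(A)$. Hence all ports of $K$ are on the same side of $A$. If $K=\CP(S)$, we are done. Otherwise, Lemma~\ref{lem:heavy} shows that all hubs and the ports of all heavy clusters in $\CK$ are on one common side. Each remaining cluster $K\in\CK$ is joined to a hub by an edge of $E_K$, so its ports are on that side too.
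\end{proof}

\subsection{Choosing the Contraction}\label{sec:contract}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Let $S$ be a piece with $|S|\ge2$. Let $Q_S$ be the simple graph on the ordinary clusters of $S$ in which two clusters are adjacent if an edge of $G$ joins them. By Lemma~\ref{lem:stable}(c), the union of a cluster is connected in $G$. So $Q_S$ is an induced minor of $G$, and its maximum degree is at most $\Delta$. Apply Lemma~\ref{lem:fragile} to $Q_S$ with the weights $c(K)=w(L(K))$ and with $2p$ in place of $p$. This gives a set $X_S$ of clusters, which we call \emph{marked}. Let $Z_S$ consist of the hubs of $S$ and the ports of its marked clusters.

Let $Y$ be the union of the links of all marked clusters of all pieces. By Lemma~\ref{lem:disjoint},
\[w(Y)\le\frac1{2p}\sum_S\ \sum_{K\in V(Q_S)}w(L(K))\le\frac{w(E(G))}{2p}.\]
Put $x(e)=1$ for $e\in Y$ and $x(e)=1/q$ for all other edges. If a set $A$ splits some $Z_S$, then Lemma~\ref{lem:tie} shows that $d(A)>q$ or that $\delta(A)$ meets $Y$. In both cases $x(\delta(A))\ge1$. Apply Theorem~\ref{thm:gw} to all the sets $Z_S$ at once, with cost $0$ on $Y$ and cost $w$ elsewhere. We get a set $F$ such that every $Z_S$ lies in one $F$-component, and
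\[w(F)\le w(Y)+\frac{2\,w(E(G))}q\le\frac{w(E(G))}p.\]

It remains to bound the treewidth. For each piece $S$ with $|S|\ge2$, start with the tree decomposition of $Q_S-X_S$ from Lemma~\ref{lem:fragile}, or with one empty bag if this graph is empty. Replace every cluster by its ports. Then add $Z_S$ and the ports of all special clusters of $S$ to every bag. The resulting tree $\CT_S$ of bags has the following properties.
\begin{enumerate}[label=(\Roman*)]
\item The vertices that occur are exactly the ports of the children of $S$, and each occurs in a connected set of bags.
\item For each child $P$, some bag contains all ports of $P$.
\item For each edge between two children, some bag contains both ends. Indeed, either one end is in all bags, or the two ends belong to equal or adjacent vertices of $Q_S-X_S$.
\item Every bag contains all ports of $S$.
\end{enumerate}
For every child $P$ of $S$ with $|P|\ge2$, join any node of $\CT_P$ to a node of $\CT_S$ given by (II).

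We claim that the result is a tree decomposition of $G$. Each edge is covered by (III), applied to the smallest piece containing both ends. For a vertex $v$, let $V(G)=S_0\supset\dots\supset S_r=\{v\}$ be the pieces containing it. Since $v$ has a neighbor, there is a least $j\ge1$ such that $v$ is a port of $S_j$. Then $v$ is a port of every $S_i$ with $i\ge j$. So $v$ occurs in a nonempty connected part of $\CT_{S_{j-1}}$, in all bags of $\CT_{S_i}$ for $j\le i<r$, and nowhere else. The joining edges connect these occurrences, which proves the claim.

Apart from $Z_S$, a bag of $\CT_S$ contains the ports of $\Oh(\Delta p^2\log(\Delta p))+\tau$ clusters. These are $\Oh(\Delta^2p^2\log(\Delta p))=\Oh(p^8\log p)$ vertices. As $Z_S$ lies in one $F$-component, Observation~\ref{obs:tw} gives the required decomposition of $G/F$. All steps other than the construction of the pieces take polynomial time.
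\end{proof}

\subsection{String Graphs}\label{sec:strings}

For string graphs we contract neighborhoods of short paths. The first lemma is an analogue of the fundamental cycle separator of Lipton and Tarjan \cite{LT}. Neighborhoods of shortest paths in string graphs were used before in the game of cops and robber \cite{GGJKK}. A \emph{root path} of a rooted tree is a path that starts at the root.

\begin{lemma}\label{lem:three}
Every rooted spanning tree of a connected $n$-vertex string graph $G$ has three root paths, not necessarily distinct, such that deleting the closed neighborhood of their union leaves components with at most $n/2$ vertices.
\end{lemma}

\begin{proof}
Suppose not. Take a representation by sets $R_v$ in a plane graph $P$. After adding vertices and edges, we may assume that $P$ is a simple triangulation with at least four vertices. Fix a vertex $o$ in the set $R_r$ of the root $r$.

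For each $x\in V(P)$ we choose a root path $\rho_x$ and a walk $\pi_x$ in $P$ from $x$ to $o$. The walk first follows a shortest path from $x$ to $\bigcup_vR_v$, which ends in some $R_v$. We let $\rho_x$ be the root path ending at $v$, and the walk continues to $o$ inside the union of the sets $R_u$ with $u$ on $\rho_x$. Thus every $u$ for which $R_u$ meets $\pi_x$ belongs to $N[\rho_x]$.

Let $xy$ be an edge of $P$. By assumption, $G-N[\rho_x\cup\rho_y]$ has a component $B_{xy}$ with more than $n/2$ vertices. The set $R(B_{xy})=\bigcup_{u\in B_{xy}}R_u$ is connected and avoids $\pi_x$ and $\pi_y$. Let $\Gamma_{xy}$ be the sum modulo $2$ of the edges of $\pi_x$, $xy$, and $\pi_y$. This is an even subgraph, so it is the boundary of exactly two sets of faces, which are complementary. All faces incident with a vertex of $R(B_{xy})$ lie in the same one of these sets. Let $\CF_{xy}$ be the other one.

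Consider a face $f$ with vertices $x,y,z$. The sum $\Gamma_{xy}+\Gamma_{yz}+\Gamma_{zx}$ is the boundary of $f$. Hence the sum $\CF_{xy}+\CF_{yz}+\CF_{zx}$ modulo $2$ is $\{f\}$ or its complement. The graph $G-N[\rho_x\cup\rho_y\cup\rho_z]$ has a component $B$ with more than $n/2$ vertices, and $B\subseteq B_{xy}\cap B_{yz}\cap B_{zx}$. A face incident with a vertex of $R(B)$ is different from $f$ and lies in none of the three sets. Therefore
\[\CF_{xy}+\CF_{yz}+\CF_{zx}=\{f\}.\]
Now sum this equation over all faces. Every edge lies on two faces, so the left side is empty, while the right side is the set of all faces. This is a contradiction.
\end{proof}

The three paths can be found by trying all triples, so no representation is needed. To make them short, we use standard region growing \cite{GVY}. The length of a path is the sum of the lengths of its vertices.

\begin{lemma}\label{lem:grow}
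Given an $n$-vertex graph $G$ with vertex lengths $\ell\ge0$ of total $\Lambda$ and an integer $b\ge1$, one can find in polynomial time a set $X$ of $\Oh(b\log(n+1))$ vertices and, in each component of $G-X$, a rooted spanning tree whose root paths have length at most $\Lambda/b$.
\end{lemma}

\begin{proof}
We may assume $\Lambda>0$. Let $R=\Lambda/b$. Move the fewer than $2b$ vertices of length greater than $R/2$ to $X$. In the remaining graph pick a vertex $v_0$, and let $g(v)$ be the least length of a path from $v_0$ to $v$. For $r\in[R/2,R]$, the ball $B_r=\{v:g(v)\le r\}$ contains $v_0$ and has a spanning tree of the required kind. Its neighbors are the vertices $v$ with $r\in I_v=[g(v)-\ell(v),g(v))$.

Let $\phi(r)$ be $\Lambda/n$ plus the total length of the intervals $I_v\cap[0,r]$. This function is continuous, has right derivative $|N(B_r)|$, and takes values between $\Lambda/n$ and $\Lambda+\Lambda/n$. Hence some $r\in[R/2,R]$ satisfies
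\[|N(B_r)|\le\frac{2\ln(n+1)}R\,\phi(r)\le\frac{2\ln(n+1)}R\Big(\frac\Lambda n+\ell(N[B_r])\Big).\]
There are at most $n$ distinct balls to test. Add $N(B_r)$ to $X$, delete $N[B_r]$, and repeat with the same values of $R$, $\Lambda$, and $n$. The balls are the components of $G-X$, and these steps add at most $4b\ln(n+1)$ vertices to $X$.
\end{proof}

\begin{theorem}\label{thm:wstring}
Given a string graph $G$, edge weights $w$, and $p\ge2$, one can find in polynomial time a set $F\subseteq E(G)$ with $w(F)\le w(E(G))/p$ and a tree decomposition of $G/F$ of width $\Oh(p\log^3n)$.
\end{theorem}

\begin{proof}
Let $\ell(v)=w(\delta(\{v\}))$, let $J=\lfloor\log n\rfloor+1$, and let $b=6pJ$. We process connected sets $C$ recursively, starting with the components of $G$. Apply Lemma~\ref{lem:grow} to $G[C]$ to get a set $X_C$. Suppose that a component $C^*$ of $G[C]-X_C$ has more than $|C|/2$ vertices. Apply Lemma~\ref{lem:three} to its spanning tree, let $N_C$ be the closed neighborhood of the three paths in $G[C^*]$, and add to $F$ all edges of $G[C^*]$ incident with these paths. The added edges have weight at most $3\ell(C)/b$, and they connect $N_C$. If there is no such component, let $N_C=\emptyset$. Recurse on the components of $G[C]-X_C-N_C$.

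Sizes halve in each step, so there are at most $J$ levels. The sets on one level are disjoint, so a level contributes weight at most $3\ell(V(G))/b=w(E(G))/(pJ)$ to $F$. Give $C$ the bag that is the union of $X_{C'}\cup N_{C'}$ over $C'=C$ and all ancestors $C'$ of $C$. This is a tree decomposition of $G$ in which every bag meets $\Oh(Jb\log n)=\Oh(p\log^3n)$ of the $F$-components. Observation~\ref{obs:tw} completes the proof.
\end{proof}

\subsection{From Weights to Thin Lists}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:string}]
We use multiplicative weights. Let $T=\lceil4p\log(m+2)\rceil$, and start with weight $1$ on every edge. For $i=1,\dots,T$, obtain $F_i$ from Theorem~\ref{thm:weighted} or Theorem~\ref{thm:wstring} with $2p$ in place of $p$, and then double the weights of the edges in $F_i$. Each round multiplies the total weight by at most $1+1/(2p)$. So an edge that lies in $j$ of the sets satisfies $2^j\le m\cdot\exp(T/(2p))$, and hence
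\[j\le\frac T{4p}+0.73\,\frac Tp<\frac Tp.\qedhere\]
\end{proof}

\section{Algorithms on Induced-Minor-Free Graphs}\label{sec:alg}

\subsection{Permutation CSP Edge Deletion}

The algorithm follows the strategy of Marx et al.\ \cite{MMNT}, with our thin lists in place of their partitions.

\begin{proof}[Proof of Theorem~\ref{thm:csp}]
Let $G'$ be obtained from $G/(E(G)\setminus W)$ by removing isolated vertices. It belongs to the same class as $G$ and has at most $|W|$ edges. Compute a $p$-thin list $F_1,\dots,F_T$ for $G'$, and let $t$ be the bound on the width of the accompanying tree decompositions.

Try every index $i$ and every $Z_i\subseteq F_i$ with $|Z_i|\le k/p$. Let $U=(E(G)\setminus W)\cup(F_i\setminus Z_i)$. We look for an assignment that respects the lists, violates no edge of $U$, and violates as few other edges as possible. Since the maps $\pi_e$ are injective, the value of one vertex determines such an assignment on its whole $U$-component. So each $U$-component is a single variable with at most $|D|$ values, which we can list. Every other edge contributes a cost of $0$ or $1$ that depends on one variable or on two adjacent variables of $G/U$. By Observation~\ref{obs:tw}, we have a tree decomposition of $G/U$ of width at most $t+k/p$. Standard dynamic programming finds the minimum cost in time $N^{\Oh(t+k/p)}$ times a polynomial. We accept if some choice gives cost at most $k$.

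An accepted instance is clearly a yes-instance. Conversely, suppose that an assignment respects the lists and violates exactly the edges of a set $Z\subseteq W$ with $|Z|\le k$. By thinness, $|Z\cap F_i|\le k/p$ for some $i$. For this $i$ and $Z_i=Z\cap F_i$, the assignment violates no edge of $U$, so we accept.

The total running time is $N^{\Oh(p+t+k/p)}$ times a polynomial. For $H$-induced-minor-free graphs, use Theorem~\ref{thm:main} with $p=\lceil k^{1/9}\rceil$. For string graphs, use Theorem~\ref{thm:string} with $p=\lceil\sqrt k\rceil$.
\end{proof}

\subsection{An Approximation Scheme}

\begin{proof}[Proof of Corollary~\ref{cor:tsp}]
Assume $n\ge2$, so that the optimum is at least $n$. Apply Theorem~\ref{thm:weighted} with unit weights and $p=\max(2,\lceil2c/\varepsilon\rceil)$. This gives $|F|\le\varepsilon n/2$. The graph $G/F$ has bounded treewidth, so a shortest closed spanning walk in it can be found by dynamic programming. This walk is no longer than the optimum for $G$. View its edges as edges of $G$, and take a spanning tree of $F$-edges in each $F$-component. Each component contains an even number of vertices of odd degree, so adding every tree edge once or twice makes all degrees even. The result is connected, spanning, and Eulerian, and its length exceeds the optimum by at most $2|F|\le\varepsilon n$.
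\end{proof}

\section{Kernels That Only Contract Edges}\label{sec:kernel}

Deleting an edge can take a graph out of our classes, so the preprocessing may only contract edges or declare them undeletable. Known reductions have this form, and we spell them out for completeness.

\begin{theorem}[Wahlstr\"om \cite{Wahlstrom}]\label{thm:cover}
Given a graph and a set of terminals of total degree $t$, one can compute in randomized polynomial time a set of $2^{\mathrm{polylog}(t)}$ edges with the following property, with probability at least $2/3$. For every partition of the terminals, the set contains a minimum set of edges that separates the classes of the partition from one another.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
For \textsc{Edge Multiway Cut}, consider the terminals one at a time. Find a minimum cut between the current terminal and all the others, and contract the component containing the terminal. By Dahlhaus et al.\ \cite{Dahlhaus}, this preserves the optimum. Afterwards, the degree of each terminal equals the size of a minimum cut that isolates it. In a yes-instance these degrees sum to at most $2k$, and we reject otherwise. Isolated terminals can be ignored, so $|D|\le2k$. Let $W$ be the set given by Theorem~\ref{thm:cover}.

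For \textsc{Edge Bipartization}, if $k\le\log n$, then the $2^{\Oh(k)}\cdot n^{\Oh(1)}$ time algorithm of \cite{GGHNW} solves the instance in polynomial time. Otherwise, the $\Oh(\log n)$-approximation of \cite{GVY} either lets us reject or gives a set $S$ of $\Oh(k^2)$ edges such that $G-S$ has a proper $2$-coloring $\varphi$. Replace each edge $uv\in S$ by two pendant edges, one at $u$ and one at $v$, that end in new terminals. Apply Theorem~\ref{thm:cover} to this graph. Let $W$ consist of $S$ and the original edges in the resulting set.

To see that $W$ contains an optimal solution, let $\psi$ be a $2$-coloring of $G$ with the fewest monochromatic edges, and let $f=\psi\oplus\varphi$. An edge outside $S$ is monochromatic under $\psi$ exactly when $f$ differs on its ends. Partition the terminals according to the value of $f$ at their neighbors. The computed set contains a minimum cut $Z$ for this partition, and $|Z|$ is at most the number of monochromatic edges outside $S$. Let $f'$ be a $\{0,1\}$-labeling that gives each terminal the value of its class and differs only across edges of $Z$. An edge that is monochromatic under $f'\oplus\varphi$ is either an edge of $Z$, or an edge of $S$ with one of its pendant edges in $Z$, or an edge of $S$ that is monochromatic under $\psi$. So $f'\oplus\varphi$ is optimal, and all its monochromatic edges are in $W$.

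In both cases, restricting deletions to $W$ cannot turn a no-instance into a yes-instance.
\end{proof}

\appendix

\section{Lower Bounds}\label{sec:lower}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Theorem~\ref{thm:main} shows that (i) implies (ii). Suppose that (i) fails. There is a constant $\beta>0$ such that, for arbitrarily large $n$, some cubic $n$-vertex graph $J$ has $\tw(J)\ge\beta n$; expanders have this property \cite{GM}. Subdivide every edge of $J$ twice. The resulting graph is an induced minor of some graph in $\CC$. Let $B_u$ be the branch set of $u\in V(J)$.

For each edge $uv$ of $J$, consider the union of the branch sets of its two subdivision vertices. In this union, take a shortest path from a neighbor of $B_u$ to a neighbor of $B_v$. The path is induced and has at least two vertices. Only its first vertex is adjacent to $B_u$, and only its last vertex is adjacent to $B_v$. Add the first vertex to $B_u$ and the others to $B_v$. After doing this for all edges, delete every vertex outside the sets $B_u$. Since $\CC$ is hereditary, we obtain a graph $G\in\CC$. It is partitioned into connected sets $B_u$, with exactly one edge between $B_u$ and $B_v$ if $uv\in E(J)$ and none otherwise. We identify these $3n/2$ edges with $E(J)$.

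Let $p=\lceil3/\beta\rceil$. Every $p$-thin list for $G$ has a member $F$ with $|F\cap E(J)|\le3n/(2p)\le\beta n/2$. Contracting, in addition, all edges inside the sets $B_u$ turns $G/F$ into $J/(F\cap E(J))$. By Observation~\ref{obs:tw},
\[\tw(G/F)\ge\tw(J)-|F\cap E(J)|\ge\beta n/2.\]
As $p$ is fixed and $n$ is arbitrarily large, (ii) fails.
\end{proof}

\end{document}
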